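\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fz}{\mathfrak z}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\reg}{\mathrm{reg}}

\begin{document}

\title{Conjugate loci of symmetric spaces and of quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A complete Riemannian manifold that has at each point the conjugate locus,
with multiplicities, of a simply connected compact symmetric space is
shown to be covered by that space. In the absence of factors of rank one,
the theorem extends to quotients of singular Riemannian foliations.
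\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a complete connected Riemannian manifold. For $v\in T_pM$ we set
$$
\mu(v)=\dim\ker d_v\exp_p .
$$
The function $\mu$ records the conjugate locus together with its
multiplicities. Let $S$ be a simply connected compact symmetric space,
$\fp$ one of its tangent spaces and $\mu_S$ the corresponding function on
$\fp$. It is given by the Stiefel diagram, from which Bott and Samelson
read off the homology of the loop space of $S$ (\cite{BS}). Our main
result says that it determines the metric.

\begin{thm}\label{main}
Let $M$ be a complete connected Riemannian manifold and let $S$ be a simply
connected compact symmetric space. Assume that for each $p\in M$ there is
a linear isomorphism $I:\fp\to T_pM$ with $\mu\circ I=\mu_S$.
\begin{enumerate}
\item If the maps $I$ are isometries, then the universal covering of $M$ is
isometric to $S$.
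\item If $S$ has no factor of dimension two, then, with no further
assumption on the maps $I$, the universal covering of $M$ arises from $S$
by rescaling the irreducible factors.
\end{enumerate}
\end{thm}

Nothing is assumed about the curvature, the topology or the isometries of
$M$, nor about the dependence of $I$ on $p$.

For a sphere $S$, the first statement is the Wiedersehen theorem of Green,
Berger, Kazdan, Weinstein and Yang (\cite{Green}, \cite{Besse},
\cite{Yang}). For the other spaces of rank one it follows from the Blaschke
conjecture, proved in the recent preprint \cite{OAI}. Our contribution is
the case of rank at least two, including products like $S^2\times S^2$.
We quote the rank one theorems for the factors of rank one, once these have
been split off. In particular, \cite{OAI} is needed only if $S$ has a
projective space as a factor. The rank rigidity theorems of \cite{Ball} and
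\cite{SSW} also recognize symmetric spaces by their Jacobi fields, but under
a bound on the curvature.

\begin{rem}
The assumption is needed at more than one point, as is seen at the poles
of a rotationally symmetric sphere. Multiplicities cannot be omitted
either: as sets, the conjugate loci of $\mathbb{CP}^n$ and of a round
sphere are congruent.
\end{rem}

Terng and Thorbergsson have conjectured that a compact manifold with the
homotopy type of a compact symmetric space is symmetric if all of its
points are taut (\cite{TT}; see also \cite{Lei}, \cite{Wie}). In rank one
this is equivalent to the Blaschke conjecture. We do not prove their
conjecture. Theorem~\ref{main} reaches its conclusion from a different
assumption on conjugate points, and, apart from two-dimensional factors,
reduces it to determining the conjugate loci up to linear maps.

Our second result concerns quotients. Lytchak and Thorbergsson showed that
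a closed singular Riemannian foliation of a complete manifold has no
horizontal conjugate points exactly when its quotient is a good orbifold
without conjugate points (\cite{LT}, Theorem 1.7). For group actions this
describes variational completeness. We obtain a counterpart in which
conjugate points are prescribed instead of forbidden.

Let $\mathcal F$ be such a foliation, let $H_x$ be the normal space of the
leaf through a regular point $x$, and let $v\in H_x$. Along the geodesic
$\gamma_v$ consider the $\mathcal F$-Jacobi fields that are tangent to the
leaf at time $1$, modulo those that are tangent to the leaves at all times.
We denote the dimension of this space by $\mu^h(v)$.

\begin{thm}\label{quot}
Let $\mathcal F$ be a closed singular Riemannian foliation on a complete
connected Riemannian manifold $M$. Let $S$ be a simply connected compact
symmetric space without factors of rank one. The following statements are
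equivalent:
\begin{enumerate}
\item for each regular point $x$ there is a linear isometry
$I:\fp\to H_x$ onto the normal space with $\mu^h\circ I=\mu_S$;
\item $M/\mathcal F$ is isometric to $S/\Gamma$ for a finite group
$\Gamma$ of isometries of $S$.
\end{enumerate}
\end{thm}

The leaves are then taut by \cite{Wie}, Theorem D, just as the orbits of a
variationally complete action are.

We proceed as follows. Section \ref{prelim} collects facts on symmetric
spaces and Jacobi fields. In Section \ref{frames} we show that the maps $I$
form a smooth bundle, and that the resulting projection of $TM$ to a Weyl
chamber is invariant under the geodesic flow. In Section \ref{period} we
prove that the components of this projection generate commuting flows,
periodic up to isometries. The structure could still have torsion at this
stage, as do the nearly integrable structures of \cite{BN}. In Section
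\ref{holonomy} we see that torsion would create too many conjugate points
on long singular geodesics. Both theorems then follow from Simons' holonomy
theorem; this way of concluding goes back to \cite{Ball}.

\section{Preliminaries}\label{prelim}

\subsection{Symmetric spaces}\label{symm}
We refer to \cite{Helg} for the following facts. Let $n$ be the dimension
and $r$ the rank of $S$, and let $K$ be the connected isotropy group. The
irreducible factors of $S$ give a decomposition $\fp=\bigoplus\fp_i$ into
inequivalent irreducible $K$-modules. Fix a maximal abelian subspace
$\fa\subset\fp$ and a closed Weyl chamber $C\subset\fa$. Each orbit of $K$
meets $C$ exactly once, and the distance between two orbits is the distance
between their points in $C$.

We have $\fp=\fa\oplus\bigoplus_{\alpha>0}\fp_\alpha$, where $\alpha$ runs
through the positive restricted roots. Set $m_\alpha=\dim\fp_\alpha$.
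The normal space of the orbit $Kx$ at $x\in\fa$ is
$$
\fz_x=\fa\oplus\bigoplus_{\alpha>0,\ \alpha(x)=0}\fp_\alpha .
$$
If $x$ is regular and $\xi\in\fa$, then $kx\mapsto k\xi$ is a normal field
along $Kx$. Its derivative at $x$ acts on $\fp_\alpha$ as multiplication
by $\alpha(\xi)/\alpha(x)$. A regular orbit spans $\fp$. Since it is
connected and analytic, so does each of its non-empty open subsets.

The function $\mu_S$ is $K$-invariant and is given on $\fa$ by
\begin{equation}\label{diagram}
\mu_S(x)=\sum_{\alpha>0,\ \alpha(x)\in\pi\mathbb Z\setminus\{0\}}m_\alpha .
\end{equation}
It does not change when the factors of $S$ are rescaled. Let
$\Lambda\subset\fa$ be the lattice on which all roots take values in
$\pi\mathbb Z$, and let $\Lambda^{\reg}$ be the set of its regular elements.
Then $\mu_S=n-r$ holds exactly on $K\Lambda^{\reg}$. This set is a locally
finite union of orbits, and the rays through it are dense in $\fp$.

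\subsection{Jacobi fields}
We identify $TM$ with $T^*M$ and denote the symplectic form by $\omega$,
the foot point map by $\pr$ and the time one map of the geodesic flow
by $\phi$. The space $T_vTM$ is the space of Jacobi fields along $\gamma_v$.
The {\it focal index} of a Lagrangian subspace at time $t$ is the dimension
of the space of its elements that vanish at $t$. We need the following
standard fact (\cite{Ly}; \cite{LT}, Lemma 5.1).

\begin{lem}\label{cont}
The times at which a Lagrangian has non-zero focal index are discrete. If
the focal index vanishes at $a$ and $b$, then the sum of the focal indices
over $[a,b]$ is unchanged by small perturbations of the geodesic and the
Lagrangian.
\end{lem}

Let $v\in T_pM$ and $E=\ker d_v\exp_p$. For $u\in T_pM$ let $J_u$ be the
Jacobi field along $\gamma_v$ with $J_u(0)=0$ and $J_u'(0)=u$, so that
$J_u(1)=d_v\exp_p(u)$. The form $\langle J_u(1),J_{u'}'(1)\rangle$ is
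symmetric. In particular, $J_{u'}'(1)$ is orthogonal to the image of
$d_v\exp_p$ if $u'\in E$. For $\delta\in T_pM$ and $u,u'\in E$ we set
$$
Q_\delta(u,u')=\langle(\nabla d\exp_p)_v(\delta,u),J_{u'}'(1)\rangle .
$$

\begin{lem}\label{schur}
The forms $Q_\delta$ are symmetric, $Q_v$ is positive definite, and
$Q_u(u',u'')=Q_{u'}(u,u'')$ for $u,u',u''\in E$. For $y$ near $v$ in $TM$
there are symmetric forms $\Sigma(y)$ on $E$, smooth in $y$, such that
$\Sigma(y)$ has nullity $\mu(y)$ and $d_v\Sigma(\delta)=Q_\delta$ for all
$\delta\in T_pM$.
\end{lem}

\begin{proof}
The identity $Q_u(u',\cdot)=Q_{u'}(u,\cdot)$ is the symmetry of the second
derivative. From $d_{tv}\exp_p(u)=J_u(t)/t$ we get
$Q_v(u,u)=|J_u'(1)|^2$.

The linear map $u\mapsto J_u'(1)+cJ_u(1)$ is invertible after
complexification for $c=\sqrt{-1}$, hence also for some real $c$. Fix such
a $c$ and trivialize $TM$ near $p$. The symmetric form
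$\langle J_u(1),J_{u'}'(1)+cJ_{u'}(1)\rangle$, computed along $\gamma_y$,
has nullity $\mu(y)$ for $y$ near $v$. At $v$ its kernel is $E$, and the
derivative of its restriction to $E$ in the direction $\delta$ is
$Q_\delta$. Let $\Sigma(y)$ be the Schur complement of its block on
$E^\perp$.
\end{proof}

\section{Adapted frames}\label{frames}

Until Subsection \ref{quotients}, $M$ is as in Theorem~\ref{main}. An
{\it adapted frame} is a linear isomorphism $I:\fp\to T_pM$ with
$\mu\circ I=\mu_S$; in case (1) of the theorem we admit only isometries.
If $I$ is adapted, so is $I\circ k$ for $k\in K$. All geodesics from a
given point reach a conjugate point within bounded distance, so the
universal covering of $M$ is compact. We may therefore assume that $M$ is
compact and simply connected.

\subsection{Regular lattice points}
We first show that the exponential map collapses the orbits of regular
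lattice points, as it does in $S$.

\begin{lem}\label{collapse}
Let $I$ be an adapted frame at $p$, let $\lambda\in\Lambda^{\reg}$, and
consider the forms $Q$ at $v=I\lambda$.
\begin{enumerate}
\item For $\xi\in\fa$ the eigenvalues of $Q_{I\xi}$ with respect to $Q_v$
are the numbers $\alpha(\xi)/\alpha(\lambda)$, each root $\alpha>0$ being
counted $m_\alpha$ times. For $y\in\fp$ we have $Q_{Iy}=0$ if and only if
$y$ is tangent to $K\lambda$ at $\lambda$.
\item The kernel $E$ is the tangent space of $I(K\lambda)$, and $\exp_p$
is constant on $I(K\lambda)$.
\end{enumerate}
Moreover, the pull back of the metric by $I$ is $K$-invariant.
\end{lem}

\begin{proof}
We have $\dim E=n-r$. Thus $\Sigma$ vanishes along $I(K\lambda)$, and
$Q_{Iy}=0$ for tangent vectors $y$. Let $\xi\in\fa$ and $s\in\mathbb R$. By
\eqref{diagram}, for small $\epsilon>0$ the nullity of
$\epsilon^{-1}\Sigma(v+\epsilon(I\xi-sv))$ is the sum of the $m_\alpha$
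with $\alpha(\xi)=s\alpha(\lambda)$. The limit $Q_{I\xi}-sQ_v$ has at least
this nullity. Since $\sum m_\alpha=\dim E$, this proves (1).

Let $P_\xi$ be the operator representing $Q_{I\xi}$ with respect to $Q_v$.
These operators commute by a theorem of Motzkin and Taussky (\cite{MT});
here is the short argument. Choose $\xi_0$ at which the different
functionals $\alpha/\alpha(\lambda)$ have different values. The eigenspaces
$E_\alpha$ of $P_{\xi_0}$ are indexed by the indivisible positive roots and
have dimension $m_\alpha+m_{2\alpha}$. Differentiating the eigenvalues of
$P_{\xi_0+s\xi}$ at $s=0$, we see that the diagonal block of $P_\xi$ on
$E_\alpha$ is the scalar $\alpha(\xi)/\alpha(\lambda)$. These blocks account
for the whole trace of $P_\xi^2$, so all other blocks vanish.

We now use the symmetry of the second derivative, as Warner does in
\cite{Warner}. Let $u\in E_\alpha$ and let $\zeta$ be the $\fa$-component
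of $I^{-1}u$. If $u'\in E_\beta$ is $Q_v$-orthogonal to $u$, then
$$
\frac{\beta(\zeta)}{\beta(\lambda)}\,Q_v(u',u')=Q_u(u',u')=Q_{u'}(u,u')=0 .
$$
Hence $\beta(\zeta)=0$ for all roots $\beta$ not proportional to $\alpha$,
and also for $\beta=\alpha$ if $\dim E_\alpha\geq2$. If $\alpha$ belongs to
a factor of rank at least two, it lies in the span of the roots not
proportional to it. So $\zeta=0$, unless $\alpha$ belongs to a factor of
dimension two. In that case $I$ is an isometry and $\zeta$ lies in the line
of $\fa$ belonging to this factor. The Gauss lemma gives
$0=\langle u,v\rangle=\langle\zeta,\lambda\rangle$, and again $\zeta=0$.

Thus $E$ is the tangent space of $I(K\lambda)$. The same holds at each point
of this connected submanifold, which proves (2). By the Gauss lemma the norm
is constant on $I(K\lambda)$. The last claim follows, since the rays through
$K\Lambda^{\reg}$ are dense.
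\end{proof}

\subsection{Smoothness}
Let $H\subset GL(\fp)$ be the group of adapted frames of $S$ at the base
point. Its identity component $H_0$ preserves every component of
$K\Lambda^{\reg}$ and hence, by density, every $K$-orbit. Conversely, an
endomorphism $X$ of $\fp$ such that $Xx$ is tangent to $Kx$ for all
$x\in K\Lambda^{\reg}$ generates a group preserving all $K$-orbits. Hence
$X$ lies in the Lie algebra $\fh$ of $H$.

\begin{lem}\label{smooth}
The group $H$ is compact, and the adapted frames form a smooth principal
$H$-subbundle $\mathcal P$ of the frame bundle of $M$.
\end{lem}

\begin{proof}
Lemma~\ref{cont}, applied to short intervals, shows that a limit of adapted
frames is adapted. An adapted frame maps the domain in $\fp$ bounded by the
first conjugate locus onto the corresponding domain in $T_pM$. Locally in
$p$, the latter domains contain a ball of fixed radius, and they are
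uniformly bounded by Lemma~\ref{cont}. Thus adapted frames and their
inverses are locally bounded. It follows that $H$ is compact and that the
coset of adapted frames at $p$ depends continuously on $p$.

Let $\tilde I$ be a smooth local frame that is adapted at $p_0$, and let
$\mathfrak m$ be a complement of $\fh$ in $\mathfrak{gl}(\fp)$. Near $p_0$
we find a continuous map $X$ to $\mathfrak m$ with $X(p_0)=0$ such that
$\tilde I_p\,e^{X(p)}$ is adapted. For $x\in K\Lambda^{\reg}$ let
$\Sigma_x$ be the family of Lemma~\ref{schur} at $\tilde I_{p_0}x$. Then
$$
\Sigma_x(\tilde I_p\,e^{X(p)}x)=0
$$
for $p$ near $p_0$. By Lemma~\ref{collapse}, the linearization of this
equation in $X$ says that $Xx$ is tangent to $Kx$. These linear conditions
have no common non-zero solution in $\mathfrak m$, and the same is true for
finitely many of them. By the implicit function theorem $X$ is smooth.
\end{proof}

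Since $M$ is simply connected, each of the finitely many components of
$\mathcal P$ is a principal $H_0$-bundle. We fix a component $\mathcal P_0$
and define
$$
\sigma:TM\to C,\qquad \sigma(Ix)=x\quad\text{for } I\in\mathcal P_0,\ x\in C .
$$
We set $Z^x=\sigma^{-1}(x)$ and $Z^x_p=Z^x\cap T_pM$. Each $Z^x$ is a
compact smooth bundle over $M$ with fiber $Kx$. A vector $v$ is called
{\it regular} if $\sigma(v)$ is regular. On the open and dense set of
regular vectors, $\sigma$ is a smooth submersion.

For a local section $I$ of $\mathcal P_0$ we describe the Levi-Civita
connection by
$$
\nabla_{Iu}(Ix)=I\tau_ux,\qquad u,x\in\fp .
$$
At each point, $\tau_ux$ is bilinear in $u$ and $x$. Our goal is to prove
$\tau_u\in\fh$.

\subsection{First integrals}
The mean index of geodesics gives the first piece of information on $\tau$.

\begin{prop}\label{integral}
The map $\sigma$ is invariant under the geodesic flow. After rescaling the
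factors of $S$, all frames in $\mathcal P_0$ are isometries.
\end{prop}

\begin{proof}
Set $\rho=\sum_{\alpha>0}m_\alpha\alpha$. By \eqref{diagram} and the Morse
index theorem,
$$
\lim_{T\to\infty}\frac{\mathrm{ind}(\gamma_v|_{[0,T]})}{T}
=\frac{\rho(\sigma(v))}{\pi}.
$$
Removing a fixed initial segment changes the index by an amount bounded
independently of $T$. Hence $\rho\circ\sigma$ is invariant under the flow.

If $Ix(t)$ is the velocity of a geodesic, then $x'=-\tau_xx$. Let $w$ be
an element of the Weyl group and let $x$ lie in the interior of $wC$. The
differential of $\sigma\circ I$ at $x$ is $y\mapsto w^{-1}y_{\fa}$, where
$y_{\fa}$ denotes the $\fa$-component. Therefore
$$
\rho\big(w^{-1}(\tau_xx)_{\fa}\big)=0 .
$$
The left hand side is a polynomial in $x$, so this holds for all $x\in\fa$
and all $w$. Since $\rho$ is regular, its Weyl orbit spans $\fa^*$. Thus
$(\tau_xx)_{\fa}=0$. Applying this to all sections $I\circ k$, we see that
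$\sigma$ is invariant on regular vectors and, by continuity, everywhere.

By Lemma~\ref{collapse} we have $|Ix|^2=\sum a_i|x_i|^2$, where $x_i$ is
the component of $x$ in $\fp_i$ and the $a_i$ are positive smooth functions
on $M$. The function $|Ix|^2$ and all the $|x_i|^2$ are first integrals.
Hence $\sum da_i(Ix)\,|x_i|^2=0$ for all $x$. Taking $x\in\fp_i$ shows
$da_i(I\fp_i)=0$. Taking $x=x_i+sx_j$ with $j\neq i$, the term linear in
$s$ shows $da_i(I\fp_j)=0$. So the $a_i$ are constant.
\end{proof}

From now on we assume that the frames in $\mathcal P_0$ are isometries.

\section{Periodicity}\label{period}

\subsection{Translations}
Let $\lambda\in\Lambda^{\reg}\cap C$. By Lemma~\ref{collapse} there is a
smooth map $q_\lambda:M\to M$ with $\exp(Z^\lambda_p)=\{q_\lambda(p)\}$.
It plays the role of the antipodal map of a Wiedersehen manifold
(cf. \cite{Besse}).

\begin{lem}\label{transl}
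The map $q=q_\lambda$ is an isometry, and $\phi=dq$ on $Z^\lambda$.
\end{lem}

\begin{proof}
Let $v\in Z^\lambda_p$. Since $Z^\lambda$ is invariant under the geodesic
flow, we have $q(\gamma_v(t))=\gamma_v(t+1)$ for all $t$. Thus
$dq(v)=\phi(v)$. All vectors in $Z^\lambda$ have the same length, so the
first variation formula gives
$\langle dq(v),dq(u)\rangle=\langle v,u\rangle$ for all $u\in T_pM$. As
$Z_p^\lambda$ spans $T_pM$, the map $q$ is a local isometry. It is an
isometry because $M$ is compact and simply connected.
\end{proof}

We call $\lambda\in\Lambda^{\reg}\cap C$ {\it good} if $dq_\lambda$ preserves
$\sigma$ and if distinct functionals of the form $\alpha/\alpha(\lambda)$
have distinct norms. The second condition excludes finitely many
hyperplanes. As for the first one, $q_\lambda$ permutes the components of
$\mathcal P$ and $q_{j\lambda}=q_\lambda^j$, so it holds for a multiple of
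any $\lambda$. Therefore the rays through good points are dense in $C$.

\subsection{Commuting flows}
For $\xi\in\fa$ let $X_\xi$ be the Hamiltonian vector field of the function
$\langle\xi,\sigma\rangle$ on the set of regular vectors. If $v=Ix$ with
$x$ in the interior of $C$, we write $\xi(v)=I\xi$. These vectors fill the
normal space of $Z^x_p$ in $T_pM$, and $d\pr(X_\xi(v))=\xi(v)$. We also
regard $\xi(v)$ as a vertical vector in $T_vTM$; as such it satisfies
$d\sigma(\xi(v))=\xi$.

\begin{lem}\label{twist}
The functions $\langle\xi,\sigma\rangle$ Poisson commute. Let $\lambda$ be
good and set $\Theta=(dq_\lambda)^{-1}\circ\phi$. At each $v\in Z^\lambda$
we have
\begin{equation}\label{shear}
d_v\Theta(y)=y+X_{d\sigma(y)}(v)\qquad\text{for all } y\in T_vTM .
\end{equation}
\end{lem}

\begin{proof}
Write $q=q_\lambda$. The map $\Theta$ is symplectic and fixes $Z^\lambda$
pointwise. Hence the image of $d_v\Theta-\Id$ is $\omega$-orthogonal to
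$T_vZ^\lambda$, and there is a linear map $A=A_v:\fa\to\fa$ with
$$
d_v\Theta(\xi(v))=\xi(v)+X_{A\xi}(v).
$$
Projecting to $M$ we get
\begin{equation}\label{proj}
d_v\exp_p(\xi(v))=dq\big((A\xi)(v)\big).
\end{equation}
By Lemma~\ref{collapse}, $A$ is invertible. Since $\Theta$ preserves
$\sigma$, it follows that $d\sigma(X_\eta)=0$ on $Z^\lambda$ for all
$\eta\in\fa$. By homogeneity and the density of good rays, this holds at
all regular vectors. This is the first claim.

It remains to show $A=\Id$. The span of the $X_\eta$ and the vertical space
are both isotropic, so the invariance of $\omega$ under $d_v\Theta$ says
that $A$ is symmetric. Let $u,u'\in E=T_vZ^\lambda_p$. By
Lemma~\ref{transl} we have $J_{u'}'(1)=dq(u')$, and hence
$Q_v(u,u')=\langle u,u'\rangle$. Differentiate \eqref{proj} along
$Z_p^\lambda$ in the direction $u$ and take the scalar product with
$dq(u')$, which is orthogonal to the image of $d_v\exp_p$. The result is
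$$
Q_{\xi(v)}(u,u')=\big\langle\partial_u\big((A_v\xi)(v)\big),u'\big\rangle .
$$
The derivative of $A_v$ contributes a normal vector only. By Subsection
\ref{symm}, the eigenvalues of $Q_{\xi(v)}$ are therefore the numbers
$\alpha(A\xi)/\alpha(\lambda)$. By Lemma~\ref{collapse} they are also the
numbers $\alpha(\xi)/\alpha(\lambda)$. As $\xi$ is arbitrary, the transpose
of $A$ permutes the functionals $\alpha/\alpha(\lambda)$, which span
$\fa^*$. Thus $A$ has finite order and, being symmetric, is orthogonal.
Since the functionals have distinct norms, each of them is fixed.
\end{proof}

The level sets of $\sigma$ are compact, so the fields $X_\xi$ are complete.
Their time one maps $\Psi_\xi$ define an action of $\fa$ on the set of
regular vectors. This action preserves $\sigma$. Since the Hamiltonians are
homogeneous of degree one, it commutes with positive rescalings and
preserves the canonical one-form $\theta_v(y)=\langle v,d\pr(y)\rangle$.
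From $|v|=|\sigma(v)|$ we get
\begin{equation}\label{flow}
\phi(v)=\Psi_{\sigma(v)}(v).
\end{equation}

\subsection{The action of the lattice}
So far we know $\Psi_\lambda$ only on the cone over $Z^\lambda$. The
first order information in \eqref{shear} allows us to pass to all other
level sets.

\begin{prop}\label{periodic}
For each $\eta\in\Lambda$ there is an isometry $g_\eta$ of $M$ such that
$\Psi_\eta=dg_\eta$ on all regular vectors.
\end{prop}

\begin{proof}
Let $\lambda$ be good, $q=q_\lambda$ and $F=(dq)^{-1}\circ\Psi_\lambda$.
The map $dq$ is symplectic and preserves $\sigma$, so it commutes with the
action $\Psi$. The map $F$ preserves $\sigma$ and fixes $Z^\lambda$
pointwise. Comparing \eqref{shear} with the derivative of \eqref{flow}, we
find $dF=\Id$ at all points of $Z^\lambda$. With respect to the Sasaki
metric, $F$ therefore moves the points of $Z^{\lambda+\eta/k}$ by
$O(k^{-2})$ as $k\to\infty$. Since this set is $F$-invariant, $F^k$ moves
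its points by $O(k^{-1})$.

For large integers $k$, the point $\lambda_k=k\lambda+\eta$ lies in
$\Lambda^{\reg}\cap C$. For $v\in Z_p^{\lambda+\eta/k}$ we have
$$
(dq)^k\,\Psi_\eta(F^kv)=\Psi_{\lambda_k}(v)=\tfrac1k\,\phi(kv).
$$
Hence the foot point of $\Psi_\eta(F^kv)$ is $q^{-k}(q_{\lambda_k}(p))$,
which does not depend on $v$. In the limit we see that $\pr\circ\Psi_\eta$
is constant on $Z^\lambda_p$. By the density of good rays, it is constant
on $Z_p^x$ for all regular $x\in C$. Call its value $b(p,x)$.

Let $v\in Z_p^x$ and $\xi\in\fa$. The form $\theta$ vanishes on the vertical
vector $\xi(v)$, and so
$$
\langle\Psi_\eta(v),\partial_\xi b(p,x)\rangle=0 .
$$
As $v$ varies, $\Psi_\eta(v)$ runs through an open subset of
$Z^x_{b(p,x)}$, which spans the tangent space. Thus $b(p,x)=g(p)$ is
independent of $x$. The invariance of $\theta$ now reads
$\langle\Psi_\eta(v),dg(u)\rangle=\langle v,u\rangle$ for all $u\in T_pM$
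and all regular $v\in T_pM$. So $dg$ is invertible, and $\Psi_\eta$ is the
inverse of its transpose. Since $\Psi_\eta$ preserves norms, $g$ is an
isometry and $\Psi_\eta=dg$.
\end{proof}

\section{Holonomy}\label{holonomy}

Fix a point $p$ and a local section $I$ of $\mathcal P_0$. The trilinear
form
$$
T(u,x,y)=\langle\tau_ux,y\rangle
$$
on $\fp$ is skew-symmetric in its last two arguments.

\subsection{Singular lattice points}
The next lemma is where the conjugate points along singular geodesics enter.

\begin{lem}\label{coiso}
For all $\lambda\in\Lambda$ and $\xi,\eta\in\fz_\lambda$ we have
$T(\xi,\lambda,\eta)=T(\eta,\lambda,\xi)$.
\end{lem}

\begin{proof}
Composing $I$ with an element of $K$, we may assume $0\neq\lambda\in C$.
Set $v=I\lambda$ and $d=\dim K\lambda$. The function
$G=\frac12|\sigma-\lambda|^2$ is half the squared fiberwise distance from
$Z^\lambda$. Hence it is smooth near $Z^\lambda$, even if $\lambda$ is
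singular. Its Hamiltonian flow $\chi^t$ fixes $Z^\lambda$, and for regular
$w$ it is given by $\chi^t(w)=\Psi_{t(\sigma(w)-\lambda)}(w)$. From
\eqref{flow} and Proposition~\ref{periodic} we obtain, for all integers
$k\geq1$,
\begin{equation}\label{split}
\phi^k=(dg_\lambda)^k\circ\chi^k .
\end{equation}
This holds for regular vectors, and by continuity on a whole neighborhood
of $Z^\lambda$.

We linearize $\chi^t$ at $v$. Using $I$ and the connection, write the
elements of $T_vTM$ as pairs $(u,y)\in\fp\oplus\fp$ of a horizontal and a
vertical part. Let $\nu(u,y)$ be the $\fz_\lambda$-component of
$y-\tau_u\lambda$. Then $\ker\nu=T_vZ^\lambda$, and the quadratic part of
$G$ at $v$ is $\frac12|\nu|^2$. For $\xi\in\fz_\lambda$ let
$Y_\xi\in T_vTM$ be the Hamiltonian vector of the linear function
$\langle\xi,\nu\rangle$. Explicitly, $Y_\xi=(\xi,y)$ with
$\langle y,\cdot\rangle=T(\cdot,\lambda,\xi)$. The endomorphism $\Omega$ of
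$\fz_\lambda$ defined by $\Omega\xi=\nu(Y_\xi)$ satisfies
$$
\langle\Omega\xi,\eta\rangle=T(\eta,\lambda,\xi)-T(\xi,\lambda,\eta).
$$
It is skew-symmetric, and we have to prove that it vanishes. The linearized
flow solves $z'=Y_{\nu(z)}$. Therefore
\begin{equation}\label{linear}
d_v\chi^t(z)=z+Y_{\zeta(t)},\qquad
\zeta(t)=\int_0^te^{s\Omega}\nu(z)\,ds .
\end{equation}

Let $V\subset T_vTM$ be the vertical subspace and set $L_k=d_v\chi^k(V)$.
This is a Lagrangian of Jacobi fields along $\gamma_v$. By \eqref{split},
its focal index at time $t$ is $\mu((k+t)v)$. By \eqref{diagram} there is a
$t_0>0$, independent of $k$, such that this number equals $d$ for $t=0$
and vanishes for $0<|t|\leq t_0$.

Assume $\Omega\neq0$ and choose $\xi=\Omega\xi'\neq0$. Since $e^\Omega$ is
orthogonal, there are integers $k_j\to\infty$ with $e^{k_j\Omega}\to\Id$.
We may assume that the $L_{k_j}$ converge to a Lagrangian $L$. For
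$z=(0,\xi)$ we have $\zeta(k_j)=(e^{k_j\Omega}-\Id)\xi'\to0$ in
\eqref{linear}. Hence $(0,\xi)\in L$. All $L_k$ also contain the
$d$-dimensional vertical space $T_vZ_p^\lambda$. Thus $L$ has focal index
at least $d+1$ at time $0$. By Lemma~\ref{cont}, the focal indices of
$L_{k_j}$ on $[-t_0,t_0]$ add up to at least $d+1$ for large $j$. This is a
contradiction.
\end{proof}

\subsection{Vanishing of the torsion}
The rest of the computation of $\tau$ is linear algebra.

\begin{prop}\label{parallel}
We have $\tau_u\in\fh$ for all $u\in\fp$. Thus the Levi-Civita connection
reduces to $\mathcal P_0$.
\end{prop}

\begin{proof}
Since $\Lambda$ spans $\fa$, Lemma~\ref{coiso} shows that the restriction
of $T$ to $\fa$ is symmetric in the first and third argument. It is also
skew-symmetric in the last two, so it vanishes. Replacing $I$ by
$I\circ k$, we see that $T$ vanishes on every maximal abelian subspace
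of $\fp$.

Let $\beta$ be an indivisible positive root. Set $\fa_\beta=\ker\beta$, and
let $W$ be the sum of $\fp_\beta$, $\fp_{2\beta}$ and the line in $\fa$
orthogonal to $\fa_\beta$. Let $x\in\fa_\beta$. For $0\neq e\in W$ the
space $\fa_\beta\oplus\mathbb Re$ is maximal abelian. Hence
$$
T(e,x,\fa_\beta)=0\qquad\text{and}\qquad T(e,x,e)=0 .
$$
On the other hand, $\Lambda\cap\fa_\beta$ spans $\fa_\beta$, and
$W\subset\fz_\lambda$ for each $\lambda$ in this set. By
Lemma~\ref{coiso}, the form $T(\cdot,x,\cdot)$ is symmetric on $W$. So it
vanishes on $W$.

For $e\in W$ we have shown that the skew form $T(e,\cdot,\cdot)$ on $\fa$
has the hyperplane $\fa_\beta$ in its kernel. Hence it is zero. Together
with the first paragraph, this gives $T(u,\fa,\fa)=0$ for all $u\in\fp$.
In other words, $\tau_ux$ is tangent to $Kx$ for all regular $x\in\fa$.
The same holds for the conjugates of $\fa$, and therefore $\tau_u\in\fh$.
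\end{proof}

\subsection{Symmetry}\label{end}
We use the following result of Simons (\cite{Simons}). Let a compact
connected group act orthogonally and irreducibly on a Euclidean space, but
not transitively on its unit sphere. Then every algebraic curvature tensor
with values in the Lie algebra of the group is invariant, and it vanishes
if its scalar curvature does.

\begin{proof}[Proof of Theorem~\ref{main}]
The group $H_0$ preserves each $\fp_i$. By Proposition~\ref{parallel} these
subspaces define parallel distributions, and $M=\prod M_i$ by the theorem
of de Rham. The factor $M_i$ has at each point the function $\mu$ of the
corresponding factor $S_i$ of $S$.

Assume that $S_i$ has rank at least two. The restriction of $H_0$ to
$\fp_i$ has the same orbits as $K$, so Simons' theorem applies to it. The
curvature tensors of $M_i$, read in frames from $\mathcal P_0$, and of $S_i$
both take values in its Lie algebra. Hence the first is $c$ times the
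second, for a function $c$ on $M_i$. Since $S_i$ is Einstein and of
dimension at least three, $c$ is constant by Schur's lemma. The curvature
tensor of $M_i$ is then parallel, and the distance to the first conjugate
point shows $c=1$. Thus $M_i$ is isometric to $S_i$.

Assume that $S_i$ has rank one. Then along all geodesics of the simply
connected manifold $M_i$ the first conjugate point occurs at the same
distance and with the same multiplicity. By the theorem of Allamigeon and
Warner (\cite{Besse}, Chapter 5), the injectivity radius of $M_i$ equals
its diameter. Such a manifold is a compact symmetric space of rank one
(\cite{OAI}). If $S_i$ is a sphere, the multiplicity is $\dim M_i-1$ and
the Wiedersehen theorem (\cite{Besse}, \cite{Yang}) suffices. Finally, a
simply connected compact symmetric space of rank one is determined by its
dimension and by the distance and multiplicity of its first conjugate
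points. So $M_i$ is isometric to $S_i$.
\end{proof}

\subsection{Quotients}\label{quotients}
Geodesics, Jacobi fields and the function $\mu$ are defined on a complete
Riemannian orbifold by means of charts (\cite{LT}, Subsection 2.4).

\begin{prop}\label{orb}
Let $S$ have no factors of rank one. Let $B$ be a complete connected
Riemannian orbifold that has isometric adapted frames at a dense set of
points. Then $B=S/\Gamma$ for a finite group of isometries $\Gamma$.
\end{prop}

\begin{proof}
Limits of adapted frames are adapted, so they exist at all points of all
charts. Replace $B$ by its universal orbifold covering. It is compact,
since minimizing geodesics have no interior conjugate points. We check that
the preceding arguments apply to $B$.

The exponential map and the flows lift locally to smooth maps between
charts, and all differentiations are performed on these lifts. As $B$ is
simply connected as an orbifold, $\mathcal P_0$ and $\sigma$ are defined as
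before. So Section \ref{frames} is unchanged.

In Section \ref{period}, the maps $q_\lambda$ and $g_\eta$ are maps of $B$
with smooth local lifts. The proofs that they are local isometries need
only an open piece of a regular orbit, since such a piece spans $\fp$.
Hence they apply to the local lifts. Thus $q_\lambda$ and $g_\eta$ are
orbifold coverings of $B$ by itself, and so they are isometries. The limit
argument in Proposition~\ref{periodic} uses only distances in the orbifold
$TB$. It shows that $\pr\circ\Psi_\eta$ is constant on $Z_p^x$, and then so
are its local lifts, because charts have finite fibers.

The proofs of Lemma~\ref{coiso} and Proposition~\ref{parallel}, and the
computation of the curvature tensor in Subsection \ref{end}, now apply in
each chart, with the local version of de Rham's theorem. So all charts are
locally isometric to $S$. A complete orbifold modelled on $S$ and its
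isometry group is a quotient of $S$ by a discrete group (\cite{BH},
Chapter III.$\mathcal G$). This group is finite, since $S$ is compact.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{quot}]
Set $B=M/\mathcal F$. Suppose first that $B$ is an orbifold. Then
$\mathcal F$ is infinitesimally polar, and horizontal geodesics project to
orbifold geodesics (\cite{LT}, Subsections 3.2 and 5.4). Let $x$ be regular
and $v\in H_x$, and identify $H_x$ with the tangent space of a chart
of $B$. We claim that $\mu^h(v)=\mu(v)$.

By \cite{LT}, Lemma 5.2 and Subsection 5.3, $\mu^h(v)$ is the dimension of
the space of solutions of Wilking's transversal Jacobi equation
(\cite{Wilk}) along $\gamma_v$ that vanish at the times $0$ and $1$. The
solutions vanishing at $0$ are the transversal parts of the fields $J_u$
with $u\in H_x$ orthogonal to $v$. The variation $\exp(t(v+su))$ also
defines a Jacobi field in $B$, and this field has the same norm as the
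transversal part of $J_u$ at all times at which $\gamma_v$ is regular. These
times are dense, so the norms agree at time $1$. This proves the claim.
In particular, (2) implies (1).

Now assume (1). By \eqref{diagram} there is an $\epsilon>0$ such that no
horizontal geodesic of length less than $\epsilon$ starting at a regular
point has horizontal conjugate points. Near a point at which $\mathcal F$
fails to be infinitesimally polar, that is, at which the curvature of the
quotient explodes, there are arbitrarily short regular geodesics with
horizontal conjugate points (\cite{LT}, proof of Proposition 5.6). So
$\mathcal F$ is infinitesimally polar, and $B$ is a complete Riemannian
orbifold by \cite{LT}, Theorem 1.4. By the claim, $B$ has isometric adapted
frames at a dense set of points. Proposition~\ref{orb} gives (2).
\end{proof}

\begin{thebibliography}{SSW05}

\bibitem[Bal85]{Ball} W. Ballmann,
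\emph{Nonpositively curved manifolds of higher rank},
Ann. of Math. 122 (1985), 597--609.

\bibitem[Bes78]{Besse} A. Besse,
\emph{Manifolds all of whose geodesics are closed}, Springer, 1978.

\bibitem[BH99]{BH} M. Bridson and A. Haefliger,
\emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[BN07]{BN} M. Bobie\'nski and P. Nurowski,
\emph{Irreducible $SO(3)$ geometry in dimension five},
J. Reine Angew. Math. 605 (2007), 51--93.

\bibitem[BS58]{BS} R. Bott and H. Samelson,
\emph{Applications of the theory of Morse to symmetric spaces},
Amer. J. Math. 80 (1958), 964--1029.

\bibitem[Gre63]{Green} L. Green,
\emph{Auf Wiedersehensfl\"achen}, Ann. of Math. 78 (1963), 289--299.

\bibitem[Hel78]{Helg} S. Helgason,
\emph{Differential geometry, Lie groups, and symmetric spaces},
Academic Press, 1978.

\bibitem[Lei06]{Lei} M. Leitschkis,
\emph{Pointwise taut Riemannian manifolds},
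Comment. Math. Helv. 81 (2006), 523--541.

\bibitem[LT10]{LT} A. Lytchak and G. Thorbergsson,
\emph{Curvature explosion in quotients and applications},
J. Differential Geom. 85 (2010), 117--139. Numbers refer to the arXiv
version of September 2007.

\bibitem[Lyt09]{Ly} A. Lytchak,
\emph{Notes on the Jacobi equation},
Differential Geom. Appl. 27 (2009), 329--334.

\bibitem[MT52]{MT} T. Motzkin and O. Taussky,
\emph{Pairs of matrices with property L},
Trans. Amer. Math. Soc. 73 (1952), 108--114.

\bibitem[Ope26]{OAI} OpenAI,
\emph{The metric Blaschke theorem}, preprint, September 2026,
github.com/openai/math.

\bibitem[Sim62]{Simons} J. Simons,
\emph{On the transitivity of holonomy systems},
Ann. of Math. 76 (1962), 213--234.

\bibitem[SSW05]{SSW} K. Shankar, R. Spatzier and B. Wilking,
\emph{Spherical rank rigidity and Blaschke manifolds},
Duke Math. J. 128 (2005), 65--81.

\bibitem[TT97]{TT} C.-L. Terng and G. Thorbergsson,
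\emph{Taut immersions into complete Riemannian manifolds}, in: Tight and
taut submanifolds, MSRI Publications 32, 1997, 181--228.

\bibitem[War65]{Warner} F. Warner,
\emph{The conjugate locus of a Riemannian manifold},
Amer. J. Math. 87 (1965), 575--604.

\bibitem[Wie11]{Wie} S. Wiesendorf,
\emph{Taut submanifolds and foliations}, arXiv:1112.5965.

\bibitem[Wil07]{Wilk} B. Wilking,
\emph{A duality theorem for Riemannian foliations in nonnegative sectional
curvature}, Geom. Funct. Anal. 17 (2007), 1297--1320.

\bibitem[Yan80]{Yang} C. T. Yang,
\emph{Odd-dimensional wiedersehen manifolds are spheres},
J. Differential Geom. 15 (1980), 91--96.

\end{thebibliography}

\end{document}
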